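\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hX}{\widehat X}
\newcommand{\ou}{\overline u}
\newcommand{\uu}{\underline u}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Weak uniqueness for diffusions with piecewise continuous coefficients.\\
Application to the averaging of SDE-BSDE with several fast components}
\author{Claude}
\date{Autonomous unpublished manuscript}
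\maketitle

\begin{abstract}
We prove uniqueness in law for uniformly nondegenerate It\^o equations whose diffusion matrix is piecewise continuous, in every dimension and with time dependence. The pieces may be cut out by finitely many $C^1$ hypersurfaces, with no transversality assumption, or they may be arbitrary semialgebraic or subanalytic sets. More generally, the matrix may be a continuous function of the point and of a bounded map definable in an o-minimal structure. This extends the theorem of Bass and Pardoux, in which the matrix is constant on polyhedra. The $W^2_p$ estimates fail for such coefficients, and the proof compares instead two rates of decay at a point of discontinuity. As an application, we obtain an averaging principle for SDE-BSDE in non periodic media with any number of fast variables. The generator may depend on $z$, and the control process converges in law for the norm topology of $L^2$.
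\end{abstract}

\noindent{\bf Key words}: \textit{martingale problem, weak uniqueness, discontinuous coefficients, o-minimal structures, averaging in the Ces\`aro sense, BSDEs, homogenization.}

\section{Introduction}

An averaging principle is usually proved in two steps. One shows that every limit point of the perturbed processes solves an averaged equation, and then that this equation has only one solution. In periodic or stationary ergodic media the averaged coefficients are regular and the second step is harmless. In non periodic media they are in general discontinuous, and the second step becomes the main obstacle.

The model case is due to Khasminskii and Krylov \cite{KK}. They consider a diffusion $X^\eps$ whose generator has the form
\begin{equation}\label{Leps}
\cL^\eps=\sum_{i,j=1}^d a_{ij}\Big(\frac{x_1}{\eps},x_2\Big)\partial_{ij}+\sum_{i=1}^d b_i\Big(\frac{x_1}{\eps},x_2\Big)\partial_i,
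\qquad x=(x_1,x_2)\in\R^n\times\R^{d-n},
\end{equation}
with $n=1$ and a null recurrent fast component. The averaged coefficients are ratios of Ces\`aro means. These means differ at $+\infty$ and $-\infty$, so the averaged matrix jumps across $\{x_1=0\}$. Weak uniqueness for the limit is a hypothesis in \cite{KK}, and it was taken up by Krylov in \cite{K04}. Bahlali, Elouaflin and Pardoux \cite{BEP1,BEP2} added a backward component,
\begin{equation}\label{bsde}
Y^\eps_t=H(X^\eps)+\int_t^T f\Big(\frac{X^{1,\eps}_r}{\eps},X^{2,\eps}_r,Y^\eps_r,Z^\eps_r\Big)dr-\int_t^T Z^\eps_r\,dM^\eps_r ,
\end{equation}
where $M^\eps$ is the martingale part of $X^\eps$. In \cite{BEP2}, where $f$ depends on $z$, the identification of the limit rests on the $W^{1,2}_p$ theory of Kim and Krylov \cite{KimK} for coefficients which are rough in one direction.

When $n\ge2$, the averaged matrix jumps across several hypersurfaces, which meet along edges of any codimension up to $n$. Both tools are then missing. For every $p\ne2$, the $W^2_p$ estimate fails for some matrix which is constant on the four quadrants of the plane \cite{DKim}. Weak uniqueness, which is true for continuous coefficients \cite{SV} and false for measurable ones \cite{N,S99}, has been obtained for piecewise regular coefficients only in special geometries. Bass and Pardoux \cite{BP} proved it when the matrix is \emph{constant} on each piece of a polyhedral partition. Variable coefficients were treated when the discontinuities lie on a hyperplane \cite{Gao,Kim,KimK}, at isolated points or on very small sets \cite{CEF,K92,S94}, or on affine subspaces under structural conditions \cite{K04}. For coefficients which are rough in two variables, Sobolev solvability and uniqueness within a class of ``good'' solutions are proved in \cite{DKr,K19}. We know of no earlier result which covers, for instance, a matrix that is continuous on each closed orthant of $\R^4$.

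In the present paper we prove weak uniqueness for piecewise continuous coefficients in any dimension (Theorem \ref{thmain}). The interfaces may be curved, may move, may meet in any number and may be tangent to each other. No modulus of continuity is imposed on the pieces. We then deduce the averaging principle for \eqref{Leps}--\eqref{bsde} with any $n$ (Theorem \ref{thav}).

Let us describe the method. If uniqueness fails, the largest and the smallest values of some additive functional define two functions $\ou\neq\uu$, and their difference attains its maximum at a point of discontinuity. At that point the matrix has a tangent, which is homogeneous of degree zero and invariant along a subspace. The tangent diffusion, started at distance $r$ from this subspace, escapes before touching it with probability of order $r^\gamma$. This forces $\ou-\uu$ to drop from its maximum by at least $r^{\gamma+o(1)}$ at distance $r$. On the other hand, $\ou$ and $\uu$ are both flat to an order $r^\beta$ with $\beta>\gamma$, which is a contradiction. The strict inequality $\beta>\gamma$ survives small perturbations, and this is why continuity of the pieces is enough.

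Several ingredients are known. The use of Harnack's inequality around one singular point, in Section \ref{secpoint}, goes back to \cite{BP}, to an argument of Caffarelli used in \cite{CEF}, and to \cite{K92}. The elimination of variables on which the coefficients do not depend is in \cite{BP,K04}. The blow-up argument is in the style of Simon \cite{Si}, and the induction is modelled on Federer's dimension reduction. The new point is the transfer of the gap $\beta>\gamma$ to edges along which the coefficients vary (Theorem \ref{threm}).

Section 2 contains the assumptions and the statements. Sections 3 and 4 prove the uniqueness theorems, and Section 5 the averaging theorem. The standard facts we use are collected in the Appendix.

\section{Formulation of the problem and the main results}

\subsection{Notations}

Points of $\R^{1+d}$ are written $p=(t,x)$. We put $\|p\|=|t|^{1/2}+|x|$ and $Q_r=(-r^2,r^2)\times B_r$, where $B_r$ is the open ball of radius $r$ centred at $0$. For $\lambda\in(0,1]$, $\Sy^d_\lambda$ is the set of symmetric $d\times d$ matrices with eigenvalues in $[\lambda,\lambda^{-1}]$. A \emph{coefficient} is a Borel map $a:\R^{1+d}\to\Sy^d_\lambda$, for some $\lambda$.

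Let $X$ be the canonical process on $C(\R_+;\R^d)$. For $p=(t,x)$ we write $\hX_s=(t+s,X_s)$. We denote by $\cP_a(p)$ the set of laws under which $X$ is a martingale with
\[
X_0=x,\qquad \langle X^i,X^j\rangle_s=2\int_0^s a_{ij}(\hX_r)\,dr .
\]
For an open set $O\subset\R^{1+d}$, $\tau_O$ is the exit time of $\hX$ from $O$. We say that $a$ is \emph{well posed in $O$} if, for each $p\in O$, all laws in $\cP_a(p)$ coincide up to time $\tau_O$. When $O$ is not mentioned, it is the whole space. The \emph{singular set} $\Sigma(a)$ is the closed set of points having no neighbourhood in which $a$ is well posed.

The word \emph{definable} refers to an o-minimal expansion of the real field \cite{vdD,vdDM}. The reader may replace it everywhere by ``semialgebraic''. Bounded subanalytic sets are also definable in such a structure.

\subsection{Assumptions}

The first assumption describes the discontinuities allowed in the uniqueness theorem.

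\medskip\noindent\textbf{Assumption (A).} Every point of $\R^{1+d}$ has an open neighbourhood $O$ in which one of the following holds almost everywhere.
\begin{trivlist}
\item (A1) $a(p)=A(p,\sgn g_1(p),\dots,\sgn g_N(p))$, where $A:O\times\{-1,1\}^N\to\Sy^d_\lambda$ is continuous, $g_i\in C^1(O)$, and $\nabla_xg_i\neq0$ on $\{g_i=0\}$.
\item (A2) $a(p)=A(p,\theta(p))$, where $\theta$ is a definable map from $\R^{1+d}$ into a compact set $\Theta\subset\R^N$ and $A:O\times\Theta\to\Sy^d_\lambda$ is continuous.
\end{trivlist}

In (A1) the hypersurfaces $\{g_i=0\}$ may intersect in an arbitrary way. When $\theta$ takes finitely many values, (A2) says that $a$ is piecewise continuous for a definable partition. It also allows matrices such as $A(x,x_1/|x_1|)$ with $x_1\in\R^n$.

The next two assumptions concern the system \eqref{Leps}--\eqref{bsde}, where $1\le n\le d$, $Y^\eps$ takes its values in $\R^m$ and $Z^\eps$ in $\R^{m\times d}$. The fast variable is $\xi=x_1/\eps$.

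\medskip\noindent\textbf{Assumption (B).}
\begin{trivlist}
\item (B1) $a:\R^d\to\Sy^d_\lambda$ is continuous, and Lipschitz in $x_2$ uniformly in $\xi$. The drift $b$ is bounded and Borel.
\item (B2) $f(\xi,x_2,y,z)$ is Borel and uniformly Lipschitz in $(y,z)$, and $f(\cdot,\cdot,0,0)$ is bounded. The functional $H:C([0,T];\R^d)\to\R^m$ is bounded and continuous.
\end{trivlist}

\noindent\textbf{Assumption (C): limits in the Ces\`aro sense.} There are finitely many disjoint open semialgebraic cones $C_l\subset\R^n$, whose union has full measure, and a Borel function $\rho(\xi,x_2)$ with values in $[\lambda,\lambda^{-1}]$, Lipschitz in $x_2$ uniformly in $\xi$, with the following properties.
\begin{trivlist}
\item (C1) For every closed ball $B\subset C_l$, all small $\eps$ and all $x_2$, we have $\sum_{i,j\le n}\partial_{\xi_i}\partial_{\xi_j}(\rho a_{ij})=0$ in the interior of $\eps^{-1}B$, in the sense of distributions.
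\item (C2) Let $g$ be one of the functions $1$, $a_{ij}$, $b_i$, $f_i(\cdot,\cdot,y,z)$. For every $x_2$ and every ball $B\subset C_l$, the mean of $(\rho g)(\cdot,x_2)$ over $\eps^{-1}B$ tends, as $\eps\to0$, to a limit $(\rho g)^l(x_2)$ which does not depend on $B$.
\end{trivlist}
The averaged coefficients $\bar a$, $\bar b$, $\bar f$ are defined almost everywhere by
\begin{equation}\label{bar}
\bar g(x)=\frac{(\rho g)^l(x_2)}{\rho^l(x_2)}\qquad\text{for } x_1\in C_l .
\end{equation}

\begin{remark}
Condition (C1) says that $\rho$ is an invariant density for the fast motion away from the boundaries of the cones. For $n=1$ it holds with $\rho=1/a_{11}$ and the two half-lines, and \eqref{bar} is the formula of \cite{KK,BEP2}. For any $n$, it holds with $\rho=\prod_j\alpha_j^{-1}$ when the fast block of $a$ is ${\rm diag}(\alpha_j(\xi_j,x_2))$. There are then $n$ null recurrent components, and the natural cones are the orthants. It also holds when each cone is filled, outside a bounded layer along its boundary, with its own smooth periodic medium.
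\end{remark}

\subsection{The main results}

\begin{theorem}[Weak uniqueness]\label{thmain}
Let $a$ be a coefficient satisfying {\rm(A)} and let $b$ be bounded and Borel. Then, for every starting point $(t,x)$, the equation
\[
dX_s=b(t+s,X_s)\,ds+\sqrt{2a(t+s,X_s)}\,dW_s,\qquad X_0=x,
\]
has a weak solution, and it is unique in law.
\end{theorem}

By Proposition \ref{A1} and Girsanov's theorem, this solution is then the limit in law of the diffusions associated with any regularization of $a$. Theorem \ref{thmain} is deduced from the following criterion, which requires no regularity of the set $F$.

\begin{theorem}[Removable singularities]\label{threm}
Let $O\subset\R^{1+d}$ be open, let $F$ be a relatively closed null subset of $O$, and let $a$ be well posed in $O\setminus F$. Assume that each $p_0=(t_0,x_0)\in F$ has one of the two following properties.
\begin{trivlist}
\item{\rm(i)} Some neighbourhood of $p_0$ contains no point of $F$ with $t>t_0$.
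\item{\rm(ii)} There are $k\ge1$, a linear surjection $\Lambda:\R^d\to\R^k$ and a Borel map $c:\R^k\to\Sy^d_\lambda$, positively homogeneous of degree zero, such that the coefficient $\Lambda c\Lambda^*$ is well posed in dimension $k$ and
\begin{gather}
a(t_0+r^2t,x_0+rx)\longrightarrow c(\Lambda x)\quad\text{locally in measure as } r\downarrow0,\label{tan}\\
|\Lambda(x-x_0)|=o(\|p-p_0\|)\quad\text{as } p=(t,x)\to p_0 \text{ in } F.\label{flat}
\end{gather}
\end{trivlist}
Then $a$ is well posed in $O$.
\end{theorem}

We turn to averaging. Let $X^\eps$ be the diffusion with generator \eqref{Leps} started at $x^\eps$, and let $(Y^\eps,Z^\eps)$ be the square integrable solution of \eqref{bsde} in the filtration of $X^\eps$.

\begin{theorem}[Averaging of the SDE-BSDE]\label{thav}
Assume {\rm(B)} and {\rm(C)}, and let $x^\eps\to x$. The martingale problem for $(\bar a,\bar b)$ started at $x$ has a unique solution $X$. If $M$ denotes its martingale part, the equation
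\begin{equation}\label{bsdebar}
Y_t=H(X)+\int_t^T\bar f(X_r,Y_r,Z_r)\,dr-\int_t^TZ_r\,dM_r
\end{equation}
has a unique square integrable solution in the filtration of $X$. As $\eps\to0$,
\[
\Big(X^\eps,\ Y^\eps,\ \int_0^\cdot Z^\eps dM^\eps,\ Z^\eps\Big)\Longrightarrow\Big(X,\ Y,\ \int_0^\cdot Z\,dM,\ Z\Big),
\]
for the uniform topology on the first three components and the norm topology of $L^2(0,T)$ on the last one.
\end{theorem}

When $H(X)=H_0(X_T)$, the functions $v^\eps(T,x)=Y^\eps_0$ and $v(T,x)=Y_0$, for processes started at $x$, are the probabilistic solutions of the system
\[
\partial_tv^\eps=\cL^\eps v^\eps+f(x_1/\eps,x_2,v^\eps,\nabla v^\eps),\qquad v^\eps(0,\cdot)=H_0,
\]
and of its averaged version. Since $x^\eps\to x$ is arbitrary in Theorem \ref{thav}, we obtain the following.

\begin{corollary}[Homogenization of the PDE]
Under {\rm(B)} and {\rm(C)}, $v^\eps(T,\cdot)\to v(T,\cdot)$ locally uniformly, for every $T>0$.
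\end{corollary}

\begin{remark}
We take the data bounded, whereas \cite{BEP2} allows some growth in the slow variable. We make no claim of Sobolev regularity for $v$. The convergence obtained in \cite{BEP2} is that of $(Y^\eps,\int Z^\eps dM^\eps)$ in the $\mathbf S$-topology, for $n=m=1$.
\end{remark}

\section{Proof of Theorem \ref{threm}}

\subsection{Harmonic functions}

A locally bounded Borel function $u$ on an open set $O$ will be called \emph{$a$-harmonic} if, for each $p\in O$, there exists $P\in\cP_a(p)$ such that
\[
u(p)=\E^Pu(\hX_\nu)\quad\text{for all stopping times }\nu\le\tau_{O'}\text{ and all open sets } O'\Subset O \text{ containing } p.
\]
Such a function is continuous, by Proposition \ref{A3}, and satisfies the maximum principle. It remains $a$-harmonic if we add an affine function of $x$. The law $P$ may depend on $u$, so a sum of $a$-harmonic functions need not be $a$-harmonic. It is so when $a$ is well posed in $O$, since every $P\in\cP_a(p)$ can then be used. A function of $x$ alone is called $a$-harmonic in $V\subset\R^d$ if it is so in $\R\times V$.

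\begin{lemma}\label{lclos}
Let $a_j\to a$ locally in measure, all with values in $\Sy^d_\lambda$. Let $u_j$ be $a_j$-harmonic in $Q_{R_j}$, where $R_j\to\infty$, and let $(u_j)$ be locally bounded. Then a subsequence converges locally uniformly to an $a$-harmonic function on $\R^{1+d}$.
\end{lemma}

\begin{proof}
A subsequence converges to some $u$ by Proposition \ref{A3}. Fix $p$ and let $P_j$ be the law attached to $u_j$ and $p$. By Proposition \ref{A1}, a further subsequence of $(P_j)$ converges to some $P\in\cP_a(p)$. For large $R$, the process $u_j(\hX)$ stopped at $\tau_{Q_R}$ is a bounded $P_j$-martingale when $j$ is large. Since $\tau_{Q_R}$ is $P$-a.s.\ continuous, $u(\hX)$ stopped at $\tau_{Q_R}$ is a $P$-martingale.
\end{proof}

\subsection{A single singular point}\label{secpoint}

In this subsection $k\ge2$, and $c$ is a time independent coefficient on $\R^k$ which is well posed in $\R\times(\R^k\setminus\{0\})$. We denote by $\tau^r$ the first time at which $|X|=r$. The sphere being connected, Harnack's inequality gives a constant $C_0=C_0(k,\lambda)>1$ such that
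\begin{equation}\label{harnack}
\max_{|x|=r/2}h\le C_0\min_{|x|=r/2}h
\end{equation}
for every nonnegative $c$-harmonic function $h$ in $B_r\setminus\{0\}$.

\begin{lemma}\label{lgap}
There exist $\delta>0$ and $C$, depending only on $k$ and $\lambda$, with the following property. Let $u$ be $c$-harmonic in $B_R$ and let $h>0$ be $c$-harmonic in $B_R\setminus\{0\}$. Then $\mu(r)=\max_{|x|=r}|u-u(0)|/h$ satisfies
\[
\mu(r)\le C(r/s)^\delta\mu(s),\qquad 0<r\le s<R .
\]
\end{lemma}

\begin{proof}
We may assume $u(0)=0$. Fix $r<R$. The two functions $\mu(r)h\pm u$ are $c$-harmonic in the punctured ball and nonnegative on $\{|x|=r\}$. On $\{|x|=\eta\}$ they are at least $-\max_{|x|=\eta}|u|$, which tends to $0$ with $\eta$. By the maximum principle they are nonnegative for $0<|x|\le r$. In particular $\mu$ is nondecreasing.

For the law attached to $u$ at the origin, $\E u(X_{\tau^{r/2}})=0$. Hence $u$ vanishes at some point $x_*$ of the connected sphere $\{|x|=r/2\}$. Applying \eqref{harnack} twice, we get on this sphere
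\[
\mu(r)h\pm u\ \ge\ C_0^{-1}\mu(r)h(x_*)\ \ge\ C_0^{-2}\mu(r)h .
\]
Thus $\mu(r/2)\le(1-C_0^{-2})\mu(r)$, and the lemma follows by iteration.
\end{proof}

\begin{lemma}\label{lpoint}
The coefficient $c$ is well posed in the whole space.
\end{lemma}

\begin{proof}
Fix $R$ and $\varphi\in C_c(B_R\setminus\{0\})$. Let $\ou$ and $\uu$ be the functions \eqref{extr} for the cylinder $\R\times B_R$. They do not depend on $t$, are continuous, vanish on $\partial B_R$, and are $c$-harmonic near $0$. Their difference $w=\ou-\uu\ge0$ is $c$-harmonic in $B_R\setminus\{0\}$, because $c$ is well posed there. Therefore $w(x)=w(0)P_x(\tau^0<\tau^R)$, where $P_x$ is any solution started at $x$.

Suppose that $w(0)>0$. Since $|X|$ is a submartingale,
\[
h(x):=w(0)-w(x)=w(0)P_x(\tau^R<\tau^0)\ge w(0)|x|/R>0\qquad(x\ne0).
\]
By Lemma \ref{lgap}, $|\ou-\ou(0)|+|\uu-\uu(0)|=o(h)$ at the origin. This is absurd, since the left-hand side is at least $h$. Hence $w=0$.

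The process spends no time at $0$. So for every bounded Borel $\varphi$, the number $G\varphi(x)=\E\int_0^{\tau^R}\varphi(X_s)ds$ is the same for all solutions started at $x$. By conditioning and induction,
\[
\E\int_0^{\tau^R}\frac{s^j}{j!}\,\varphi(X_s)\,ds=G^{j+1}\varphi(x),\qquad j\ge0 .
\]
The operator $G$ is bounded for the supremum norm, so these moments determine the measure $\E[\varphi(X_s);s<\tau^R]\,ds$. By Proposition \ref{A2}(b), $c$ is well posed in $\R\times B_R$, and $R$ is arbitrary.
\end{proof}

\subsection{The tangent equation}

We now study the coefficient which appears in \eqref{tan}. After a linear change of variables, which only modifies $\lambda$, we have $x=(x',x'')\in\R^k\times\R^{d-k}$ and $\Lambda x=x'$. We write
\[
c=c(x')=\begin{pmatrix}c'&e^*\\ e&c''\end{pmatrix}.
\]
By hypothesis, $c'$ is homogeneous of degree zero and well posed in dimension $k$.

\begin{lemma}\label{lprod}
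The coefficient $c$ is well posed in dimension $d$.
\end{lemma}

\begin{proof}
Under any solution $P$, the component $X'$ solves the martingale problem for $c'$, and
\[
dX''=e(c')^{-1}\,dX'+\sqrt{2(c''-e(c')^{-1}e^*)}\;dB,
\]
where $B$ is a Brownian motion with $\langle B,X'\rangle=0$. Let $g$ be deterministic and bounded, with compact support, and let $\mathcal E$ be the terminal value of the exponential martingale of $\int g\,dB$. Under $\mathcal E\cdot P$, $X'$ solves the same martingale problem, so it has the same law. Thus $\E[\Psi(X')\mathcal E]=\E\Psi(X')$ for all bounded $\Psi$. The variables $\mathcal E$ are total in $L^2(\sigma(B))$, hence $B$ is independent of $X'$. This determines the law of $(X',B)$, and therefore that of $X$.
\end{proof}

Let now $\tau^r$ be the first time at which $|X'|=r$. For $0<|x'|<1$ and $0<r<1$, put
\[
\phi(x')=P_{x'}(\tau^1<\tau^0),\qquad q(r)=\min_{|x'|=r}\phi,\qquad \gamma=\inf_{0<r<1}\frac{\log q(r)}{\log r}.
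\]
The function $\phi$ is $c'$-harmonic in $B_1\setminus\{0\}$, and $\phi(x')\ge|x'|$ because $|X'|$ is a submartingale. The strong Markov property and scaling give the last inequality in
\begin{equation}\label{q}
0\le\gamma\le1,\qquad q(r)\le r^\gamma,\qquad q(rs)\ge q(r)q(s).
\end{equation}

For $\beta>0$, let $\Pi_\beta$ be the space of polynomials in $x$ of degree less than $\beta$. We say that $U$ has \emph{growth} $\beta$ if $\sup_{Q_R}|U|=O(R^\beta)$ as $R\to\infty$.

\begin{lemma}[Liouville property]\label{lliou}
There exists $\beta\in(\gamma,2)$ such that every $c$-harmonic function on $\R^{1+d}$ with growth $\beta$ belongs to $\Pi_\beta$.
\end{lemma}

\begin{proof}
Let $\alpha\in(0,1)$ be the H\"older exponent of Proposition \ref{A3}.

\medskip\noindent\textbf{Step 1:} \textit{functions of $x'$ alone.} If $k=1$, then $\gamma=1$ and every $c'$-harmonic function is affine, by optional stopping. We take $\beta=1+\alpha/2$.

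Let $k\ge2$ and let $U_0$ be $c'$-harmonic in $\R^k$. By homogeneity, $U_0(R\,\cdot)$ is also $c'$-harmonic. We apply Lemma \ref{lgap} to this function, with $h=\phi$ and $s=1/2$. We have $\phi\ge1/2$ on $\{|x'|=1/2\}$, and $\phi(x')\le C_0|x'|^\gamma$ for $|x'|\le1/2$ by \eqref{harnack} and \eqref{q}. Hence
\[
|U_0(x')-U_0(0)|\le C\Big(\frac{|x'|}R\Big)^{\gamma+\delta}\sup_{B_R}|U_0|,\qquad |x'|\le R/2 .
\]
Taking $U_0$ linear shows that $\gamma+\delta\le1$. We take $\beta=\gamma+\delta/2<1$. Letting $R\to\infty$, we see that $U_0$ is constant if it has growth $\beta$.

\medskip\noindent\textbf{Step 2:} \textit{the general case.} By Lemma \ref{lprod}, the $c$-harmonic functions on $\R^{1+d}$ form a vector space, which is invariant under translations in $(t,x'')$. If such a function $U$ has growth $\beta'$, then by Proposition \ref{A3} the difference between $U$ and any fixed translate has growth $\beta'-\alpha$. A function with negative growth vanishes.

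Let $U$ have growth $\beta$. All its differences in $(t,x'')$ of order greater than $\beta/\alpha$ vanish, so $U$ is a polynomial in $(t,x'')$ for each $x'$. Since $\beta<2$,
\[
U=U_0(x')+x''\cdot U_1(x').
\]
The components of $U_1$ are differences of translates of $U$, so they are $c$-harmonic. Taking $|x''|=1+|x'|$ shows that they have growth $\beta-1<\alpha$. By Proposition \ref{A3} they are constant, and they vanish if $\beta<1$. Then $U_0$ is $c'$-harmonic with growth $\beta$, and Step 1 applies.
\end{proof}

\subsection{Two rates of decay}

In this subsection $p_0=0$ satisfies (ii), the coordinates are those of the previous subsection, and $\beta$ is given by Lemma \ref{lliou}. We put $a_r(t,x)=a(r^2t,rx)$.

\begin{lemma}\label{lup}
If $u$ is $a$-harmonic near $0$, then $\omega(r):=\min_{\ell\in\Pi_\beta}\sup_{Q_r}|u-\ell|$ is $O(r^\beta)$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $u$ be bounded and $a$-harmonic in $Q_{r_0}$, and suppose that $r^{-\beta}\omega(r)$ is unbounded. Choose $r_j\in[1/j,r_0]$ at which this quantity is at least half of its supremum over $[1/j,r_0]$. Then $r_j\to0$ and
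\[
\omega(Rr_j)\le2R^\beta\omega(r_j),\qquad 1\le R\le r_0/r_j .
\]
Let $\ell_j$ be a minimizer at scale $r_j$ and put $u_j(t,x)=(u-\ell_j)(r_j^2t,r_jx)/\omega(r_j)$. This function is $a_{r_j}$-harmonic, and its distance to $\Pi_\beta$ in $L^\infty(Q_1)$ is $1$.

The best approximations of $u_j$ on $Q_{2^i}$ and on $Q_{2^{i+1}}$ differ by at most $C2^{i\beta}$ on $B_{2^i}$. They therefore differ by at most $C2^{i\beta}(R/2^i)^{\deg}$ on $B_R$ for $R\ge2^i$, where $\deg<\beta$ is the largest degree in $\Pi_\beta$. Summing over $i$, we get $\sup_{Q_R}|u_j|\le CR^\beta$ for $1\le R\le r_0/(2r_j)$.

By \eqref{tan} and Lemma \ref{lclos}, a subsequence of $(u_j)$ converges to a $c$-harmonic function with growth $\beta$. Its distance to $\Pi_\beta$ in $L^\infty(Q_1)$ is $1$, in contradiction with Lemma \ref{lliou}.
\end{proof}

\begin{lemma}\label{llow}
Let $h$ be continuous in $Q_{r_0}$ and $a$-harmonic in $Q_{r_0}\setminus F$. Assume that, in $\{t\ge0\}$, $h$ is nonnegative and vanishes only at points of $F$. Then $\sup_{Q_r}h$ is not $O(r^\beta)$ as $r\to0$.
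\end{lemma}

\begin{proof}
For a constant $J\ge1$, to be chosen in terms of $d$ and $\lambda$, let
\[
K_r=\{0\le t\le Jr^2,\ |x'|=r,\ |x''|\le Jr\}\subset Q_{2Jr},\qquad \underline h(r)=\min_{K_r}h .
\]
By \eqref{flat}, $K_r$ does not meet $F$ when $r$ is small, and then $\underline h(r)>0$. For $\eta\ge0$, let $\Gamma_\eta$ be the set of paths $\hX$ which reach $\{|x'|>1\}$ without having left $\{t<J,\ |x'|>\eta,\ |x''|<J\}$. These sets of paths are open, and they increase to $\Gamma_0$ as $\eta\downarrow0$.

\medskip\noindent\textbf{Step 1:} \textit{the tangent diffusion.} Let $\kappa\le1/2$, $p=(t,x',x'')\in K_\kappa$ and $P\in\cP_c(p)$. Put $\nu=\tau^0\wedge\tau^2$ and $\pi=P(\tau^2<\tau^0)$. By scaling, $\pi\ge q(\kappa/2)$. It\^o's formula gives $2k\lambda\,\E\nu\le\E|X'_\nu|^2=4\pi$, and Doob's inequality gives $\E\sup_{s\le\nu}|X''_s-x''|^2\le C\pi$. We can therefore fix $J$ such that
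\[
P(\nu\ge J/2)+P\Big(\sup_{s\le\nu}|X''_s-x''|\ge J/2\Big)\le\pi/2 .
\]
As $t\le J/4$ and $|x''|\le J/2$, it follows that $P(\Gamma_0)\ge\frac12q(\kappa/2)$.

Fix $\beta'\in(\gamma,\beta)$. By the definition of $\gamma$, $q(r_1)=r_1^{\beta''}$ for some $r_1<1$ and some $\beta''<\beta'$. By \eqref{q}, $q(r_1^i)\ge r_1^{i\beta''}$. Taking $\kappa=2r_1^i$ with $i$ large, we obtain a number $\kappa\le1/2$ such that
\begin{equation}\label{escape}
P(\Gamma_0)>\kappa^{\beta'}\qquad\text{for all } p\in K_\kappa \text{ and } P\in\cP_c(p).
\end{equation}

\noindent\textbf{Step 2:} \textit{$\underline h(\kappa r)\ge\kappa^{\beta'}\underline h(r)$ for all small $r$.} Otherwise there are $r_j\to0$ and $p_j\in K_\kappa$ such that $h_j(t,x)=h(r_j^2t,r_jx)$ satisfies
\[
h_j(p_j)<\kappa^{\beta'}\min_{K_1}h_j .
\]
Let $P_j\in\cP_{a_{r_j}}(p_j)$ be the law attached to $h_j$ at $p_j$. Along a subsequence, $p_j\to p\in K_\kappa$ and $P_j\to P\in\cP_c(p)$. By \eqref{escape}, $P(\Gamma_\eta)>\kappa^{\beta'}$ for some $\eta\in(0,\kappa)$. Since $\Gamma_\eta$ is open, $P_j(\Gamma_\eta)>\kappa^{\beta'}$ for large $j$.

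By \eqref{flat}, for large $j$ the function $h_j$ is $a_{r_j}$-harmonic near the closure of
\[
O'=\{-1<t<J,\ \eta<|x'|<1,\ |x''|<J\}.
\]
On $\Gamma_\eta$ the path leaves $O'$ at a point of $K_1$, and in all cases $h_j\ge0$ at the exit point. Hence
\[
h_j(p_j)=\E^{P_j}h_j(\hX_{\tau_{O'}})\ge\kappa^{\beta'}\min_{K_1}h_j,
\]
a contradiction.

Iterating Step 2, we get $\underline h(\kappa^ir)\ge\kappa^{i\beta'}\underline h(r)$ for a fixed small $r$ and all $i$. Since $\beta'<\beta$, the lemma is proved.
\end{proof}

\subsection{End of the proof}

Let $Q=I\times B\Subset O$ be a cylinder and let $\varphi\in C_c(Q\setminus F)$. Let $\ou$ and $\uu$ be defined by \eqref{extr}. It is enough to prove that $w=\ou-\uu$ vanishes. Indeed, the process spends no time in the null set $F$, so Proposition \ref{A2}(b) then shows that $a$ is well posed in $Q$, and such cylinders cover $O$.

The functions $\ou$ and $\uu$ are $a$-harmonic near each point of $F\cap Q$. The function $w\ge0$ is continuous, tends to $0$ at the top and on the lateral boundary of $Q$, and is $a$-harmonic in $Q\setminus F$, where $a$ is well posed. Suppose that $w$ is positive at some time $s\in I$. Among the points where $w$ attains its maximum over $\overline Q\cap\{t\ge s\}$, choose $p_0=(t_0,x_0)$ with the largest time coordinate. Then $p_0\in Q$, and $h=w(p_0)-w$ satisfies
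\[
h(p_0)=0,\qquad h\ge0\ \text{ for } t=t_0,\qquad h>0\ \text{ for } t>t_0 .
\]

Let $p_1=(t_0,x_1)$ be a zero of $h$, and suppose that some neighbourhood of $p_1$ contains no point of $F$ with $t>t_0$. Then $h$ is $a$-harmonic in a small cylinder $Q'=(t_0,t_0+\eta)\times(x_1+B_r)\Subset Q$. If $\eta/r^2$ is small, the process started in $Q'$ close to $p_1$ leaves $Q'$ through its top with probability at least $1/2$. On the top, $h$ has a positive minimum. This contradicts the continuity of $h$ at $p_1$.

Consequently every zero of $h$ in $\{t\ge t_0\}$ belongs to $F$ and fails to satisfy (i). In particular $p_0$ satisfies (ii). We move $p_0$ to the origin and use the coordinates of the last two subsections.

By Lemma \ref{lup}, applied separately to $\ou$ and to $\uu$, there are affine functions $\ell_r(x)$ such that $|h-\ell_r|\le Cr^\beta$ on $Q_r$. Since $h(0)=0$ and $h(0,\cdot)\ge0$, we have $|\ell_r(0)|\le Cr^\beta$ and $\ell_r\ge-Cr^\beta$ on $B_r$. Thus
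\[
\ell_r(x)=2\ell_r(0)-\ell_r(-x)\le3Cr^\beta\quad\text{on } B_r,
\]
and $h\le4Cr^\beta$ on $Q_r$. This contradicts Lemma \ref{llow}. Theorem \ref{threm} is proved. \qed

\section{Proof of Theorem \ref{thmain}}

Existence is recalled in Proposition \ref{A1}. By Girsanov's theorem we may take $b=0$, and by Proposition \ref{A2}(a) we have to show that $\Sigma(a)$ is empty. We first treat (A2), using the properties of definable sets listed in Proposition \ref{A4}.

\subsection{Tangents of a definable map}

Let $\theta:\R^{1+d}\to\Theta$ be definable. Write $x=(x',x'')\in\R^k\times\R^{d-k}$ with $1\le k\le d$, and consider a graph
\begin{equation}\label{graph}
S=\{(t,x):\ (t,x'')\in V,\ x'=\psi(t,x'')\},
\end{equation}
where $V\subset\R^{1+d-k}$ is open and $\psi$ is definable and of class $C^1$.

\begin{lemma}\label{ltan}
There is a definable set $S'\subset S$ with $\dim S'<\dim S$ such that the following holds at each $p_0=(t_0,x_0)\in S\setminus S'$. Put $\Lambda x=x'-D_{x''}\psi(t_0,x_0'')x''$. There exists a definable map $\vartheta:\R^k\to\Theta$, positively homogeneous of degree zero, such that
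\[
\theta(t_0+r^2t,x_0+rx)\longrightarrow\vartheta(\Lambda x)\quad\text{locally in measure as } r\downarrow0 .
\]
\end{lemma}

\begin{proof}
Put $\tilde\theta(t,x',x'')=\theta(t,x'+\psi(t,x''),x'')$. For $e=(t_0,x_0'')\in V$, the limit
\[
\tilde\theta_e(t,x',x'')=\lim_{r\downarrow0}\tilde\theta(t_0+r^2t,\ rx',\ x_0''+rx'')
\]
exists for every $(t,x)$ by the monotonicity theorem, and it is definable as a function of $(e,t,x)$.

The variation of $\tilde\theta$ on the segments parallel to a coordinate axis is bounded by a constant. Hence, for every box $V'\Subset V$, every fixed $(t,x)$ and small $r$,
\[
\int_{V'}\big|\tilde\theta(t_0+r^2t,rx',x_0''+rx'')-\tilde\theta(t_0,rx',x_0'')\big|\,dt_0\,dx_0''\le C\big(r^2|t|+r|x''|\big).
\]
Letting $r\downarrow0$, we get $\tilde\theta_e(t,x',x'')=\tilde\theta_e(0,x',0)$ for almost every $e$. By Fubini's theorem, for almost every $e$ this equality holds for almost every $(t,x)$.

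The exceptional $e$ are those for which the equality fails on a set with nonempty interior. They form a definable null set, hence a set of dimension less than $\dim V$. Let $S'$ be the part of $S$ above it. For any other $e$, put $\vartheta(x')=\tilde\theta_e(0,x',0)$. This map is definable and homogeneous of degree zero, and the rescalings of $\tilde\theta$ converge to $\vartheta(x')$ almost everywhere.

The rescalings of $\theta$ at $p_0$ are those of $\tilde\theta$, composed with the maps
\[
(t,x',x'')\longmapsto\Big(t,\ x'-\frac{\psi(t_0+r^2t,x_0''+rx'')-\psi(t_0,x_0'')}r,\ x''\Big).
\]
These maps preserve Lebesgue measure and converge locally uniformly to $(t,\Lambda x,x'')$. Approximating $\vartheta$ in measure by continuous maps, we obtain the assertion.
\end{proof}

\subsection{The case (A2)}

We call \emph{model in dimension $k$} a coefficient $A_0(\vartheta(x))$ on $\R^k$, where $\vartheta$ is a definable map into a compact set, homogeneous of degree zero, and $A_0$ is continuous. A model satisfies (A2) in the whole space.

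\begin{lemma}\label{lred}
Let $a$ satisfy {\rm(A2)} in $O$. Let $E$ be a nonempty closed definable set of dimension $j\le d$ which contains $\Sigma(a)\cap O$. If $j\ge1$, assume that all models in dimension $k=d+1-j$ are well posed. Then $\Sigma(a)\cap O$ is contained in a closed definable set $E'$ with $\dim E'<j$.
\end{lemma}

\begin{proof}
Decompose $E$ into $C^1$ cells, with $t$ as first coordinate. A cell of dimension $j$ is either contained in a hyperplane $\{t={\rm const}\}$ or, after a permutation of the space coordinates, it is a graph \eqref{graph} with $k=d+1-j$. Let $E'$ be the closure of the union of the cells of dimension less than $j$, of the frontiers $\overline S\setminus S$ of the cells $S$ of dimension $j$, and of the sets $S'$ of Lemma \ref{ltan}. Then $\dim E'<j$.

We apply Theorem \ref{threm} in $O\setminus E'$, with $F=E\cap O\setminus E'$. Near a point $p_0\in F$, the set $E$ coincides with a single cell $S$ of dimension $j$. If $S$ lies in a time slice, then (i) holds. Otherwise Lemma \ref{ltan} and the continuity of $A$ give \eqref{tan} with $c=A(p_0,\vartheta(\cdot))$, and the differentiability of $\psi$ gives \eqref{flat}. The coefficient $\Lambda c\Lambda^*$ is a model in dimension $k$, so (ii) holds. Hence $a$ is well posed in $O\setminus E'$.
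\end{proof}

We prove by induction on $d$ that $\Sigma(a)\cap O$ is empty whenever (A2) holds in $O$. Let $d\ge1$ and assume the result in all smaller dimensions.

\medskip\noindent\textbf{Step 1.} The set $\Sigma(a)\cap O$ is contained in the closure of the set of discontinuities of $\theta$, which is definable and has dimension at most $d$. As long as $j\ge2$ we have $k\le d-1$, so Lemma \ref{lred} applies by the induction hypothesis. Therefore $\Sigma(a)\cap O$ is contained in a closed definable set of dimension at most $1$.

\medskip\noindent\textbf{Step 2.} Every model $c$ in dimension $d$ is well posed. For $d=1$ this is classical, since a solution is a time change of Brownian motion. Let $d\ge2$. The set $\Sigma(c)$ is invariant under time translations and parabolic dilations. If it contained a point $(t,x)$ with $x\ne0$, it would contain the two dimensional set $\R\times\{rx:r>0\}$, contrary to Step 1. So $\Sigma(c)\subset\R\times\{0\}$, and Lemma \ref{lpoint} applies.

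\medskip\noindent\textbf{Step 3.} By Step 2, Lemma \ref{lred} can be used with $j=1$. It can always be used with $j=0$. Hence $\Sigma(a)\cap O$ is empty.

\subsection{The case (A1)}

Let (A1) hold in $O$, and put $I(p)=\{i:g_i(p)=0\}$. Suppose that $\Sigma(a)\cap O$ is not empty, and choose a point of this set at which $I=I(p)$ has the smallest cardinality. The set $I$ is not empty, because $a$ is continuous outside the hypersurfaces. In a neighbourhood $O'$ of the chosen point we have $I(p)\subset I$. By minimality, $I(p)=I$ at every point of $F=\Sigma(a)\cap O'$. In particular $F$ is a null set.

Fix $p_0\in F$, and let $\Lambda:\R^d\to\R^k$ be a linear surjection whose kernel is the orthogonal complement of the vectors $\nabla_xg_i(p_0)$, $i\in I$. Since the functions $g_i$, $i\in I$, vanish on $F$, \eqref{flat} holds. For $i\in I$,
\[
\sgn g_i(t_0+r^2t,x_0+rx)\longrightarrow\sgn\big(\nabla_xg_i(p_0)\cdot x\big)\quad\text{almost everywhere},
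\]
and the limit is a function of $\Lambda x$. The other signs are constant near $p_0$. So \eqref{tan} holds with a map $c$ which is constant on finitely many polyhedral cones. The coefficient $\Lambda c\Lambda^*$ is a model, hence it is well posed. By Theorem \ref{threm}, $a$ is well posed in $O'$, a contradiction. Theorem \ref{thmain} is proved. \qed

\section{Proof of Theorem \ref{thav}}

The matrix $\bar a$ takes its values in $\Sy^d_\lambda$, and on each set $C_l\times\R^{d-n}$ it is a Lipschitz function of $x_2$. It satisfies (A2), with $\theta$ the index of the cone. By Theorem \ref{thmain}, the averaged martingale problem has a unique solution.

Uniqueness implies the martingale representation property \cite[Theorem III.4.29]{JS}. The same is true for $X^\eps$, whose diffusion matrix is continuous. Since $f$ and $\bar f$ are Lipschitz in $(y,z)$, equations \eqref{bsde} and \eqref{bsdebar} have unique square integrable solutions, $Y^\eps_0$ and $Y_0$ are deterministic, and the usual stability estimate \cite{EPQ} holds with a constant independent of $\eps$. Below we write $g^\eps(x)=g(x_1/\eps,x_2)$.

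\subsection{Averaging of additive functionals}

As in the periodic theory \cite{AL}, the invariant density provides an energy estimate.

\begin{lemma}\label{lav}
Let $g$ be one of the functions in {\rm(C2)} and let $\chi\in C_b^\infty(\R^d)$. Then
\[
\sup_{t\le T}\Big|\int_0^t\big(\chi\,(g^\eps-\bar g)\big)(X^\eps_r)\,dr\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
By tightness and Krylov's estimate, the expected time spent by $X^\eps$ outside a large compact subset of $\bigcup_lC_l\times\R^{d-n}$ is small, uniformly in $\eps$. Using a partition of unity, we may therefore assume that $\chi\in C_c^\infty(B)$, where $B\Subset C_l\times\R^{d-n}$ is a ball of radius at most $r_*$. The constant $r_*$ is chosen below.

Let $u_\eps\in W^{2,2d}(B)$ solve $\cL^\eps u_\eps=g^\eps-\bar g$ in $B$, with $u_\eps=0$ on $\partial B$. The family $(u_\eps)$ is relatively compact in $C(\overline B)$; see \cite[Theorems 9.1, 9.15 and Corollary 9.29]{GT}.

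For small $\eps$ and every $\zeta\in W^{2,2d}_0(B)$,
\[
\Big|\int_B\rho^\eps\,\cL^\eps\zeta\,dx\Big|\le C\int_B|\nabla\zeta|\,dx ,
\]
where $C$ depends neither on $\eps$ nor on $B$. Indeed, the terms with two derivatives in $x_1$ add up to zero by (C1), and in the other second order terms we integrate by parts once in $x_2$. Taking $\zeta=u_\eps^2$, we get
\[
\lambda^2\int_B|\nabla u_\eps|^2\le C\int_B|u_\eps||\nabla u_\eps|+\Big|\int_B\rho^\eps(g^\eps-\bar g)u_\eps\Big| .
\]
If $r_*$ is small, Poincar\'e's inequality allows us to absorb the first term on the right. By (C2) and \eqref{bar}, $\rho^\eps(g^\eps-\bar g)\to0$ weakly-$*$ in $L^\infty(B)$, so the second term tends to $0$ by compactness of $(u_\eps)$. Hence $u_\eps\to0$ in $L^2(B)$, and therefore uniformly.

For every $\chi_1\in C_c^\infty(B)$, Young's inequality gives
\[
\cL^\eps(\chi_1^2u_\eps^2)\ge\lambda\chi_1^2|\nabla u_\eps|^2-C\big(\|u_\eps\|_\infty+\|u_\eps\|_\infty^2\big).
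\]
By the It\^o--Krylov formula, $\E\int_0^T(\chi_1^2|\nabla u_\eps|^2)(X^\eps_r)\,dr\to0$. Take $\chi_1=1$ on the support of $\chi$ and apply the same formula to $\chi u_\eps$, for which
\[
\cL^\eps(\chi u_\eps)=\chi(g^\eps-\bar g)+2a^\eps\nabla\chi\cdot\nabla u_\eps+u_\eps\cL^\eps\chi .
\]
All the terms, except the integral of $\chi(g^\eps-\bar g)$, tend to $0$ in $L^2$, uniformly in $t$.
\end{proof}

\subsection{Convergence of the forward component}

The family $(X^\eps)$ is tight. Take any sequence $\eps\to0$ along which it converges in law. By Skorokhod's theorem, we may assume that $X^\eps\to X$ uniformly, almost surely, each process keeping its own filtration.

The limit inherits Krylov's estimate. Approximating in measure by continuous functions, we deduce that $\phi(X^\eps)\to\phi(X)$ in $L^2(dt\times d\mathbb P)$ for every bounded Borel function $\phi$. With Lemma \ref{lav}, this gives
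\begin{equation}\label{conv}
\sup_{t\le T}\Big|\int_0^t(\chi g^\eps)(X^\eps_r)\,dr-\int_0^t(\chi\bar g)(X_r)\,dr\Big|\longrightarrow0\quad\text{in probability.}
\end{equation}
We take for $g$ the entries of $a$ and $b$, and for $\chi$ the derivatives of a test function. It follows that $X$ solves the averaged martingale problem, so its law does not depend on the sequence. Taking $\chi=1$ and $g=b_i$, we also see that $M^\eps\to M$ uniformly, in probability.

\subsection{Convergence of the backward component}

We keep this coupling and use a stability argument in the spirit of \cite{BDM}. Put $\|U\|_{\mathcal S}^2=\E\sup_{t\le T}|U_t|^2$ and $\|U\|^2_{\mathcal H}=\E\int_0^T|U_t|^2dt$.

Fix $\delta>0$. There is a step process $(\eta,\zeta)$ such that $\|Y-\eta\|_{\mathcal H}+\|Z-\zeta\|_{\mathcal H}\le\delta$ and which has the following form. On each interval $(t_j,t_{j+1}]$ of a finite partition it equals $\Psi_j(X)$, where $\Psi_j$ depends only on the path up to time $t_j$, takes finitely many values, and is almost everywhere continuous for the law of $X$. To obtain it, approximate first by a step process made of bounded continuous functionals, then round their values at levels which have probability zero.

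Let $(\eta^\eps,\zeta^\eps)$ be given by the same functionals of $X^\eps$. Almost surely it equals $(\eta,\zeta)$ from some term of the sequence on. Define
\begin{align*}
\tilde Y^\eps_t&=Y_0-\int_0^tf^\eps(X^\eps_r,\eta^\eps_r,\zeta^\eps_r)\,dr+\int_0^t\zeta^\eps_r\,dM^\eps_r,\\
\tilde Y_t&=Y_0-\int_0^t\bar f(X_r,\eta_r,\zeta_r)\,dr+\int_0^t\zeta_r\,dM_r .
\end{align*}
Then $\|\tilde Y-Y\|_{\mathcal S}\le C\delta$. Only finitely many values of $(y,z)$ occur in these integrals, and the stochastic integrals are finite sums. So \eqref{conv} shows that $\tilde Y^\eps\to\tilde Y$ and $\int\zeta^\eps dM^\eps\to\int\zeta\,dM$ uniformly, in probability. The fourth moments being bounded, both convergences hold in the norm $\|\cdot\|_{\mathcal S}$.

The pair $(\tilde Y^\eps,\zeta^\eps)$ is adapted to the filtration of $X^\eps$. It solves \eqref{bsde} with the terminal value $\tilde Y^\eps_T$ and with an error in the generator bounded by $C|\eta^\eps-\tilde Y^\eps|$. The stability estimate gives
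\[
\|Y^\eps-\tilde Y^\eps\|_{\mathcal S}+\|Z^\eps-\zeta^\eps\|_{\mathcal H}\le C\Big(\|H(X^\eps)-\tilde Y^\eps_T\|_{L^2}+\|\eta^\eps-\tilde Y^\eps\|_{\mathcal H}\Big).
\]
As $\eps\to0$, the right-hand side tends to $C(\|Y_T-\tilde Y_T\|_{L^2}+\|\eta-\tilde Y\|_{\mathcal H})\le C'\delta$, with $C'$ independent of $\delta$. Since $\delta$ is arbitrary,
\[
\|Y^\eps-Y\|_{\mathcal S}+\|Z^\eps-Z\|_{\mathcal H}+\Big\|\int_0^\cdot Z^\eps dM^\eps-\int_0^\cdot Z\,dM\Big\|_{\mathcal S}\longrightarrow0 .
\]
Theorem \ref{thav} is proved. \qed

\appendix
\section{Appendix: standard facts}

The first proposition is taken from \cite[Chapter 2]{K80}, where the It\^o--Krylov formula is also proved.

\begin{proposition}\label{A1}
The set $\cP_a(p)$ is not empty, and every law in it satisfies Krylov's estimate
\[
\E\int_0^T|g(\hX_s)|\,ds\le C(d,\lambda,T)\,\|g\|_{L^{d+1}(\R^{1+d})} .
\]
The same holds with a bounded drift, the constant then depending on its bound. Consequently $\cP_a(p)$ is unchanged when $a$ is modified on a null set. If $a_j\to a$ locally in measure with the same $\lambda$, $p_j\to p$ and $P_j\in\cP_{a_j}(p_j)$, then $(P_j)$ is tight and its limit points belong to $\cP_a(p)$.
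\end{proposition}

Solutions of a martingale problem can be conditioned and concatenated at stopping times. This has the following consequences; see \cite[Chapters 6 and 12]{SV}, and \cite[Chapter 7]{SV} for continuous coefficients. Under every $P\in\cP_a(p)$, the exit time from a cylinder containing $p$ is almost surely continuous, by nondegeneracy. Together with Proposition \ref{A1}, this supplies the compactness needed in (c).

\begin{proposition}\label{A2}
{\rm(a)} Well posedness in $O$ depends only on the restriction of $a$ to $O$, and it passes to open subsets and to unions. Thus $a$ is well posed in the complement of $\Sigma(a)$. If $a$ is continuous near $p$, then $p\notin\Sigma(a)$.

{\rm(b)} Suppose that, for every $p\in O$, the measure $\varphi\mapsto\E^P\int_0^{\tau_O}\varphi(\hX_s)ds$ is the same for all $P\in\cP_a(p)$. Then $a$ is well posed in $O$.

{\rm(c)} Let $Q=I\times B$, where $I$ is an open interval and $B$ a ball, and let $\varphi$ be bounded and continuous. The functions
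\begin{equation}\label{extr}
\ou(p)=\max_{P\in\cP_a(p)}\E^P\int_0^{\tau_Q}\varphi(\hX_s)\,ds,\qquad
\uu(p)=\min_{P\in\cP_a(p)}\E^P\int_0^{\tau_Q}\varphi(\hX_s)\,ds
\end{equation}
are bounded and Borel, and they tend to $0$ at the top and on the lateral boundary of $Q$. If $u$ is one of them and $P$ is optimal at $p$, then for all stopping times $\nu\le\tau_Q$
\begin{equation}\label{dpp}
u(p)=\E^P\Big[u(\hX_\nu)+\int_0^\nu\varphi(\hX_s)\,ds\Big].
\end{equation}
\end{proposition}

The hitting estimate of Krylov and Safonov \cite{KS} holds for every It\^o process with diffusion matrix in $\Sy^d_\lambda$. The usual deduction of H\"older continuity applies optional stopping to one starting point at a time, and gives the first assertion below. For the second, a continuous time independent $a$-harmonic function satisfies Pucci's inequalities in the viscosity sense, by It\^o's formula, and \cite[Theorem 4.3]{CC} applies.

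\begin{proposition}\label{A3}
There exist $\alpha\in(0,1)$ and $C$, depending only on $d$ and $\lambda$, with the following property. Let $u$ be bounded and Borel in $Q_{2R}$. Assume that for each $p\in Q_{2R}$ some $P\in\cP_a(p)$ satisfies \eqref{dpp} for all $\nu\le\tau_{O'}$, $O'\Subset Q_{2R}$. Then
\[
|u(p)-u(p')|\le C\Big(\frac{\|p-p'\|}R\Big)^\alpha\Big(\sup_{Q_{2R}}|u|+R^2\sup|\varphi|\Big),\qquad p,p'\in Q_R .
\]
A nonnegative time independent $a$-harmonic function in $B_{2R}$ satisfies $\sup_{B_R}u\le C\inf_{B_R}u$.
\end{proposition}

Finally, the following properties of definable sets can be found in \cite[Chapters 3, 4 and 7]{vdD} and \cite{vdDM}.

\begin{proposition}\label{A4}
{\rm(a)} Sets and maps obtained from definable ones by first order formulas, in particular by limits, closures and interiors, are definable.

{\rm(b)} A definable function of one variable is piecewise monotone and continuous. In a definable family, the number of pieces is bounded.

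{\rm(c)} A definable set is a finite disjoint union of $C^1$ cells. A cell is the graph of a definable $C^1$ map over an open set in the space of some of the coordinates. The first coordinate is among these unless it is constant on the cell.

{\rm(d)} For a nonempty definable set $S$, $\dim(\overline S\setminus S)<\dim S$. A definable subset of $\R^N$ is null if and only if it has empty interior, that is, dimension less than $N$. The set of discontinuities of a definable map on $\R^N$ has dimension less than $N$.
\end{proposition}

\end{document}
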